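# Every graph with no $K_7$ minor is 7-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no $K_7$ minor is 7-colourable. We also prove that graphs with no $K_8$ minor are 9-colourable and that graphs with no $K_9$ minor are 11-colourable. The best previous bounds were 8, 10 and 12 colours. The proofs use neither a computer search of our own nor the Four Colour Theorem.

## 1. Introduction

Hadwiger's conjecture asserts that every graph with no $K_t$ minor is $(t-1)$-colourable. It holds for $t\le6$ [15] and was recently disproved for large $t$ [13]. The first open case is $t=7$.

Albar and Gonçalves [1] proved that graphs with no $K_7$ minor are 8-colourable and that graphs with no $K_8$ minor are 10-colourable. Rolek and Song [17] gave short proofs of these bounds and showed that graphs with no $K_9$ minor are 12-colourable.

Whether seven colours suffice when $t=7$ has remained open [17, 18]. Rolek, Song and Thomas [18] showed that a minimal counterexample has at most one vertex of degree eight. Erginsoy [4] recently proved that sufficiently large 7-connected graphs with no $K_7$ minor are two-apex, which excludes minimal counterexamples above an unspecified order. Six colours are known to suffice when the excluded minor is $K_7$ with two edges deleted [2, 12], or with one edge deleted [3, 6].

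We settle the seven-colour problem and improve the next two bounds.

**Theorem 1.** *Every graph with no $K_7$ minor is 7-colourable.*

**Theorem 2.** *Every graph with no $K_8$ minor is 9-colourable. Every graph with no $K_9$ minor is 11-colourable.*

Our starting point is the method used by Rolek and Song for double-critical graphs [16]. There the extremal function for clique minors supplies a vertex of small degree. Every edge lies in many triangles, so its neighbourhood is dense and can be completed to a clique minor using paths outside it.

In our setting edges need not lie in many triangles, and we exploit both alternatives. When the completion fails, we show that certain edges lie in at most two triangles. We then contract many such edges simultaneously, producing a minor that violates the extremal bound. The outside paths are Kempe chains, as in [17].

### Notation and quoted results

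Graphs are finite and simple unless stated otherwise. We write $H_v=G[N(v)]$ and $z_+=\max(z,0)$. A vertex is *simplicial* if its neighbours form a clique. A graph is *$q$-minimal* if it is not $q$-colourable but all its proper minors are.

We use the Ramsey numbers $R(3,3)=6$ and $R(3,4)=9$, the fact that even cycles are 2-choosable, and the following results.

- **(A)** A graph on $n\ge t$ vertices with no $K_t$ minor has at most $5n-15$ edges if $t=7$ (Mader [10]), at most $6n-20$ if $t=8$ (Jørgensen [5]), and at most $7n-27$ if $t=9$ (Song and Thomas [19]).
- **(B)** Every 7-minimal graph is 7-connected (Mader [11]).
- **(C)** If a 7-connected graph on at least 19 vertices has three 5-cliques whose union has at least 12 vertices, then it has a $K_7$ minor (Kawarabayashi and Toft [7]; see also [18]).
- **(D)** Given matroids with rank functions $r_1,\dots,r_m$ on a finite set $X$, the largest size of a union of independent sets, one from each matroid, is $\min_{Z\subseteq X}\big(|X\setminus Z|+\sum_i r_i(Z)\big)$ (the matroid union theorem; see [14]).

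One further result, (E), is quoted in the next section.

## 2. Completing a neighbourhood

Let $F$ and $G$ be graphs with $V(F)\subseteq V(G)$. Call the vertices of $F$ *roots*. An *$F$-scheme* in $G$ consists of a proper colouring $f:V(G)\to V(F)$ fixing each root and, for each $ab\in E(F)$, an $a$–$b$ path $P_{ab}$ using only the colours $a,b$.

A *rooted $F$-model* consists of disjoint connected sets $B_a\ni a$, one for each root, such that $B_a$ and $B_b$ are adjacent whenever $ab\in E(F)$. Call $F$ *contractible* if every graph with an $F$-scheme has a rooted $F$-model. Kündgen, Pelsmajer and Ramamurthi [9] proved the following; see also Kriesell and Mohr [8].

- **(E)** A graph obtained from a cycle, or from a subgraph of $K_4$, by repeatedly adding a vertex of degree at most one is contractible.

The next statement was left open in [9], even for $K_{3,3}$. I recall seeing it, with a matroid union argument, in informal online notes on Hadwiger's conjecture for which I cannot supply a reference. I claim no priority for it and include a full proof.

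**Lemma 3.** *Every bipartite graph $F$ is contractible.*

*Proof.* Let $G$ have an $F$-scheme. We use induction on $|V(G)|$. We may assume that $G$ is the union of the roots and the paths $P_{ab}$, and that it has a non-root vertex.

Let $(A,B)$ be a bipartition of $F$. Let $X_0$ and $Y_0$ be the sets of non-roots with colours in $A$ and $B$, respectively. By symmetry assume $|X_0|\ge|Y_0|$, so $X_0\neq\emptyset$.

For $b\in B$, define a multigraph $M_b$ on $f^{-1}(b)$ as follows. Each $x\in X_0$ lying on a path $P_{ab}$ is an edge of $M_b$, joining the two neighbours of $x$ on that path. Let $r_b$ be the rank function of the cycle matroid of $M_b$, with the other elements of $X_0$ treated as loops. Put $r=\sum_b r_b$. Then $r(X_0)\le|Y_0|\le|X_0|$.

Choose a minimal nonempty $X\subseteq X_0$ with $r(X)\le|X|$. Every proper subset $Z$ of $X$ satisfies
$$|X\setminus Z|+r(Z)\ge|X|\ge r(X).$$
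By (D), there are pairwise disjoint sets $I_b\subseteq X$ such that $I_b$ is a forest of $M_b$ of size $r_b(X)$. In particular, the ends of each edge in $X\cap E(M_b)$ lie in the same component of $(f^{-1}(b),I_b)$.

For each such component $K$, the set $V(K)\cup E(K)$ is a connected set of vertices of $G$. These sets are pairwise disjoint, and each contains at most one root. Contract each to a vertex of colour $b$, delete the remaining vertices of $X$, and keep only the edges inherited from $G-X$.

The resulting minor is $G-X$ with some vertices of equal colour identified, so it is properly coloured. Whenever $x\in X$ lay on $P_{ab}$, its two neighbours on that path have been identified. Hence $P_{ab}$ becomes an $a$–$b$ walk in the colours $a,b$. This smaller minor has an $F$-scheme, and the model given by induction lifts to $G$. ∎

**Lemma 4.** *Let $G$ be $q$-minimal and let $\emptyset\ne X\subseteq V(G)$. For $x\in X$, let $S_x\subseteq N(x)\setminus X$ be nonempty, pairwise disjoint independent sets. Then $G-X$ has a $q$-colouring in which every $S_x$ is monochromatic.*

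*Proof.* Contract each $S_x\cup\{x\}$ and $q$-colour the resulting minor. Give $S_x$ the colour of its contracted vertex. ∎

Let $v$ be a vertex of a $q$-minimal graph $G$. Every $q$-colouring of $G-v$ uses all $q$ colours on $N(v)$. Lemma 4 therefore gives Dirac's classical inequality
$$\alpha(H_v)\le d(v)-q+1. \tag{1}$$

Call $R\subseteq N(v)$ a *Kempe set* if, in some $q$-colouring of $G-v$, it is the set of neighbours whose colour occurs exactly once on $N(v)$. Lemma 4 also gives:
$$\text{if } S\subseteq N(v) \text{ is independent and } |S|=d(v)-q+1\ge2, \text{ then } N(v)\setminus S \text{ is a Kempe set.} \tag{2}$$

A *reduction* of a graph $H$ onto $R\subseteq V(H)$ is a graph on $R$ obtained as follows. Each $s\notin R$ is either deleted or contracted into a neighbour $r\in R$. We write $s\to r$ for the latter operation; vertices outside $R$ that are not mentioned are deleted.

Call a five-vertex graph *rich* if it has a vertex of degree at least three or has independence number at most two.

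**Lemma 5.** *Let $G$ be $q$-minimal, let $R\subseteq N(v)$ be a Kempe set, and let $H'$ be a reduction of $H_v$ onto $R$.*

*(a) If $H'$ has two disjoint cliques with $c$ vertices in total, then $G$ has a clique minor of order $1+\lfloor(|R|+c)/2\rfloor$.*

*(b) If five vertices of $H'$ induce a rich graph and every other vertex has at most one non-neighbour in $H'$, then $G$ has a clique minor of order $1+|R|$.*

*Proof.* Fix a colouring defining $R$. Any two vertices $a,b\in R$ are joined by a path in their two colours, since otherwise a Kempe interchange removes the colour of $a$ from $N(v)$.

The subgraph induced by the colours of $R$ avoids $N[v]\setminus R$, and it has a rooted $F$-model for every contractible graph $F$ on $R$. Add $s$ to the branch set of $r$ whenever $s\to r$. This gives a model of $F\cup H'$ in which every branch set is adjacent to $v$.

(a) Let the cliques be $A$ and $B$. Choose $\lfloor(|R|-c)/2\rfloor$ disjoint pairs $a_i,b_i$ of other vertices of $R$. Let $F$ consist of all edges between $A\cup\{a_1,a_2,\dots\}$ and $B\cup\{b_1,b_2,\dots\}$. It is contractible by Lemma 3. Contracting the edges $a_ib_i$ in $F\cup H'$ gives a clique of order $\lfloor(|R|+c)/2\rfloor$.

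(b) Let $F$ be the complement of $H'$. If the rich graph has a vertex of degree at least three, then $F$ arises from a subgraph of $K_4$ as in (E). Otherwise the rich graph is $C_5$ or $K_3\cup K_2$. Then $F$ arises from $C_5$ as in (E), or is bipartite. In each case $F$ is contractible. ∎

## 3. Neighbourhoods on nine vertices

Given a graph $H$ with $\alpha(H)=3$ and an independent triple $S=\{s_1,s_2,s_3\}$, we use the following notation. Put $R=V(H)\setminus S$ and $N_i=N_H(s_i)$, so $R=N_1\cup N_2\cup N_3$. Let $P_i$ be the set of vertices whose only neighbour in $S$ is $s_i$. Since $\alpha(H)=3$, the set $P_i\cup\{s_i\}$ is a clique. If a three-element set $D\subseteq N_i$ contains an edge, then contracting $s_i$ into the third vertex makes $D$ a triangle.

Call a six-vertex graph $H'$ *good* if

- **(G1)** its vertex set is the union of two cliques, or
- **(G2)** it has a vertex $r$ of degree at least four such that $H'-r$ is rich.

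By Lemma 5, a good reduction onto a Kempe set gives a $K_7$ minor.

**Lemma 6.** *Let $H$ have nine vertices, no $K_4$ subgraph, and $\alpha(H)=3$. Suppose that no reduction onto the complement of an independent triple is good. Then:*

*(i) some vertex of $H$ has degree at most two;*

*(ii) every non-simplicial vertex has at least two neighbours in some independent triple;*

*(iii) for every induced path $xuy$, the graph $H-\{x,u,y\}$ has an independent triple.*

*Proof.* For every independent triple we have $|P_i|\le2$. We begin with two claims.

**Claim 1.** *Let $\{i,j,k\}=\{1,2,3\}$. If $r\in N_i\cap N_j$ has at most one non-neighbour in $P_k$, then $|N_k\setminus\{r\}|\le2$.*

After $s_i,s_j\to r$, the vertex $r$ has at least four neighbours in $R$. Suppose $D\subseteq N_k\setminus\{r\}$ has three vertices, and let $e,e'$ be the other two vertices of $R\setminus\{r\}$.

If some $d\in D$ is adjacent to $e$ or $e'$, then $s_k\to d$ gives $d$ three neighbours in $R\setminus\{r\}$. Otherwise $D$ contains an edge, since $\alpha(H)=3$. As $D$ is not a triangle, $ee'$ is also an edge, for the same reason. We then use $s_k$ to make $D$ a triangle. In both cases (G2) holds, a contradiction.

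**Claim 2.** *Let $d(c)\le2$ and $L=H-N[c]$. If $d(c)=2$, then the complement of $L$ is connected. In all cases, every vertex of $L$ has a non-neighbour in $L$.*

We have $\alpha(L)\le2$, so any six vertices of $L$ contain a triangle. Since $H$ has no $K_4$, this proves the claim when $d(c)\le1$.

Suppose $d(c)=2$ and $V(L)$ is partitioned into nonempty sets $L_1,L_2$ that are complete to each other. One of them, say $L_1$, is independent.

- If $|L_1|=2$, choose an edge in $L_2$. Contract the two vertices of $L_1$ into the other two vertices of $L_2$, one into each.
- If $|L_1|=1$, then $L_2$ has no triangle and no independent triple, so it induces a cycle $w_1w_2w_3w_4w_5$. Use $w_1,w_3\to w_2$.

In both cases $L$ becomes $K_4$. Contracting $c$ into a neighbour makes $N(c)$ a clique, so (G1) holds. This contradiction proves the claim.

*Proof of (i).* Suppose $\delta(H)\ge3$. For every independent triple, Claim 1 gives
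$$r\in N_i\cap N_j \text{ and } |P_k|\le1 \quad\Longrightarrow\quad r\in N_k \text{ and } |N_k|=3. \tag{3}$$

Fix a triple. If all $|P_k|\le1$, then at least three vertices have two or more neighbours in $S$. By (3), each $N_k$ consists of exactly these vertices and has size three. This contradicts $|R|=6$.

So assume $|P_1|=2$, and let $T$ be the triangle $P_1\cup\{s_1\}$. Since $N_3$ avoids $P_1\cup P_2$, we have $|P_2|\le1$. Similarly $|P_3|\le1$. The vertex $s_1$ has a neighbour outside $T$. Applying (3) twice shows that every such neighbour lies in $N_2\cap N_3$, and that $|N_2|=|N_3|=3$. The same argument applies with any vertex of $T$ in place of $s_1$.

As $|N_2\cup N_3|=4$, we may write $N_2=\{r,r',p_2\}$ and $N_3=\{r,r',p_3\}$, with $r$ adjacent to $s_1$. Some $w\in P_1$ is not adjacent to $r$, and hence is adjacent to $r'$. Use $s_1\to r$, $s_2\to p_2$ and $s_3\to p_3$. Now $r$ is complete to $P_1\cup\{p_2,p_3\}$, and $r'$ is adjacent to $w,p_2,p_3$. Thus (G2) holds, a contradiction.

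*Proof of (ii).* Suppose $u$ is a counterexample. Then every non-adjacent pair in $N(u)$ dominates $H$. Choose a vertex $c$ of degree at most two, different from $u$ if possible, and let $L=H-N[c]$.

*Case 1: $u\in N(c)$.* Since $u$ is not simplicial, it has a neighbour $w$ in $L$. By Claim 2 the pair $\{c,w\}$ is not dominating, a contradiction.

*Case 2: $u\in V(L)$.* No pair in $L$ dominates $c$, so $A=N[u]\cap V(L)$ is a clique. The set $B=V(L)\setminus A$ is also a clique, since $\alpha(L)\le2$. Hence $A$ and $B$ are triangles and $d(c)=2$.

As $u$ is not simplicial, it has a neighbour $x\in N(c)$. Choose non-neighbours $a\in A$ and $b\in B$ of $x$, and a non-neighbour $b'\in B$ of $a$. The pair $\{x,a\}$ is dominating, so $ab$ and $xb'$ are edges.

The triple $\{c,u,b\}$ is independent. Use $c,u\to x$ and $b\to a$. Then $x$ is adjacent to the other neighbour of $c$, to both vertices of $A\setminus\{u\}$, and to $b'$. Also $a$ is adjacent to the third vertex of $A$ and to both vertices of $B\setminus\{b\}$. Thus (G2) holds, a contradiction.

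*Case 3: $u=c$.* Then $N(c)=\{x,y\}$ is a dominating pair, and every vertex other than $c$ has degree at least three.

Suppose $s_1,s_2\in V(L)$ are non-adjacent and $x$ is adjacent to $s_1$ but not to $s_2$. Put $s_3=c$. If $x$ had two non-neighbours in $P_2$, they would form a $K_4$ with $s_2$ and $y$. So Claim 1, with $r=x$, gives $d(s_2)\le2$, a contradiction.

Since the complement of $L$ is connected, $x$ is therefore adjacent to all or none of $L$. Thus $x$ or $y$ is complete to $L$. But $L$ contains a triangle, a contradiction.

*Proof of (iii).* Put $L=H-\{x,u,y\}$ and suppose $\alpha(L)\le2$.

First assume that there is an independent triple with $s_1=x$ and $s_2=y$. The graph $L-s_3$ is rich, and after $x,y\to u$ all non-neighbours of $u$ in $R$ lie in $P_3$. Since (G2) fails, $|P_3|=2$. So $T=P_3\cup\{s_3\}$ is a triangle with no edges to $\{x,y\}$. Let $D=V(L)\setminus T$. The contractions $x,y\to u$ make $u$ complete to $D$.

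If $D$ is a triangle, the cliques $D\cup\{u\}$ and $P_3$ give (G1). Otherwise write $D=\{d,d_1,d_2\}$, where $d_1d_2$ is an edge and $dd_1$ is not. Choose a non-neighbour $w\in T$ of $d_1$. Then $w$ is adjacent to $d$, since $\alpha(L)\le2$. Take the independent triple $\{x,y,w\}$, with $x,y\to u$ and $w\to d$. The cliques $\{u,d_1,d_2\}$ and $(T\setminus\{w\})\cup\{d\}$ give (G1).

Hence no independent triple contains both $x$ and $y$. By (ii), choose an independent triple $S$ containing two neighbours of $u$. It is not contained in $L$, so by symmetry $s_3=x$. Then $y\in N_1\cap N_2$.

Neither $u$ nor $y$ lies in $P_3$. A vertex of $P_3$ would therefore form an independent triple of $L$ with $s_1,s_2$, so $P_3=\emptyset$. Claim 1, with $r=y$, now gives $d(x)\le2$. But $y$ has no non-neighbour in $H-N[x]$, contrary to Claim 2. ∎

## 4. Vertices of degree nine

In Sections 4–6, suppose that Theorem 1 is false, and let $G$ be a 7-minimal graph with no $K_7$ minor.

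**Lemma 7.** *We have $\delta(G)\ge9$ and $|V(G)|\ge30$.*

*Proof.* All degrees are at least seven, so no neighbourhood is a clique. If $d(v)\le8$, then (1) gives $d(v)=8$ and $\alpha(H_v)=2$. Take non-adjacent $s,s'\in N(v)$. By (2), the other six neighbours form a Kempe set $R$.

If $s,s'$ have a common neighbour $r\in R$, then $s,s'\to r$ gives (G2). Otherwise $R$ is covered by the non-neighbours of $s$ and the non-neighbours of $s'$, which gives (G1). Both are impossible. So $\delta(G)\ge9$, and (A) gives $|V(G)|\ge30$. ∎

Let $W$ be the set of vertices of degree nine that lie in no 5-clique, and put $J=G[W]$. For $v\in W$, the graph $H_v$ has no $K_4$, so $\alpha(H_v)=3$ by (1) and $R(3,4)=9$. By (2) and Lemma 5, Lemma 6 applies to $H_v$.

**Lemma 8.** *If $uv\in E(J)$, then the common neighbours of $u$ and $v$ in $G$ form a clique of size at most two.*

*Proof.* Suppose they do not form a clique. Then $v$ is not simplicial in $H_u$. By Lemma 6(ii), there is an independent triple $S_u\subseteq N(u)\setminus\{v\}$ with $|S_u\cap N(v)|\ge2$.

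Choose an independent set $S_v\subseteq N(v)\setminus(S_u\cup\{u\})$ with
$$|S_v|+|S_u\cap N(v)|=5.$$
If $|S_u\cap N(v)|=2$, this is possible by Lemma 6(iii). Otherwise we only need a non-adjacent pair among five vertices.

Colour $G-\{u,v\}$ by Lemma 4. The eight coloured neighbours of $u$ use at most six colours, so we can colour $u$. The neighbours of $v$ then use at most
$$9-(|S_v|-1)-(|S_u\cap N(v)|-1)=6$$
colours. So $G$ is 7-colourable, a contradiction. ∎

Thus each edge of $J$ lies in a unique maximal clique of $J$. Neighbours of $v$ in different maximal cliques through $v$ are non-adjacent, so
$$\text{each vertex lies in at most three maximal cliques of } J. \tag{4}$$
Call an edge of $J$ *thick* if it lies in a triangle of $J$, and *thin* otherwise. The next proof adapts the even-cycle argument familiar from Gallai's theorem on critical graphs.

**Lemma 9.** *Every induced 4-cycle of $J$ has a thin edge.*

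*Proof.* Suppose $v_1v_2v_3v_4$ is an induced cycle of thick edges. Indices are modulo 4. By Lemma 8, $Q_i=N[v_i]\cap N[v_{i+1}]$ is a clique of $G$.

Let $T_i=N(v_i)\setminus(Q_{i-1}\cup Q_i)$. It has no edges to $\{v_{i-1},v_{i+1}\}$, so it is a clique, since $\alpha(H_{v_i})=3$. The three cliques
$$Q_{i-1}\setminus\{v_i\},\qquad Q_i\setminus\{v_i\},\qquad T_i$$
cover the nine vertices of $H_{v_i}$, so they are disjoint triangles. By Lemma 8, a vertex of $W$ in one of these triangles has no neighbour in the other two.

Write $Q_i=\{v_i,v_{i+1},x_i,y_i\}$, where $x_i\in W$ by thickness. Choose $t_i\in T_i$ not adjacent to $y_{i-1}$. Then
$$S_i=\{x_i,y_{i-1},t_i\}$$
is an independent subset of $N(v_i)$ disjoint from the cycle. The neighbours of $x_i$ and $y_i$ on the cycle are exactly $v_i,v_{i+1}$. Those of a vertex of $T_i$ are $v_i$ and possibly $v_{i+2}$. Hence the $S_i$ are pairwise disjoint unless $t_1=t_3$ or $t_2=t_4$.

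If they are disjoint, apply Lemma 4 to the four vertices of the cycle. Each $v_i$ sees at most five colours on its seven coloured neighbours. Since a 4-cycle is 2-choosable, the colouring extends to $G$.

Otherwise we may rotate the indices so that $t_1=t_3$. Choose $t'\in T_3\setminus\{t_1\}$. Apply Lemma 4 to $v_1,v_4,v_3$ with the respective disjoint independent sets
$$\{v_2,y_4,t_1\},\qquad \{x_4,y_3,t_4\},\qquad \{x_2,x_3,t'\}.$$
Colour $v_1$ and then $v_4$. Each has eight coloured neighbours at that moment, using at most six colours. Finally, $N(v_3)$ contains a monochromatic triple and the disjoint monochromatic pair $\{v_2,t_1\}$, so $v_3$ can be coloured too. In both cases $G$ is 7-colourable, a contradiction. ∎

## 5. Contracting edges and triangles

For a graph $F$, put $\Phi(F)=|E(F)|-5|V(F)|$. A *part* is the vertex set of a triangle of $J$, or of an edge of $G$ lying in at most two triangles of $G$. Every edge of $J$ is a part.

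By Lemma 8, an outside vertex with two neighbours in a part $P$ is complete to $P$. There are at most two such vertices if $|P|=2$, and at most one if $|P|=3$. Hence
$$\sum_{x\notin P}(|N(x)\cap P|-1)_+\le2. \tag{5}$$

For disjoint parts $P,P'$, put $c(P,P')=m-1$ if the edges between them form a matching of size $m\ge1$, and put $c(P,P')=0$ otherwise. In particular, $c(\{u,v\},P')\le1$, and this value is zero if $u$ has no neighbour in $P'$.

For a family $\mathcal P$ of disjoint parts, consisting of $p_2$ edges and $p_3$ triangles, define its *gain* by
$$g(\mathcal P)=2p_2+5p_3-\sum_{\{P,P'\}\subseteq\mathcal P}c(P,P'),$$
where the sum is over unordered pairs of distinct parts. Let $G/\mathcal P$ be the simple graph obtained by contracting every part in $\mathcal P$.

**Lemma 10.** $\Phi(G/\mathcal P)\ge\Phi(G)+g(\mathcal P)$.

*Proof.* The contraction removes $p_2+2p_3$ vertices, and $p_2+3p_3$ edges inside parts. We count the parallel edges lost.

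Between a part $P$ and a vertex $x$ in no part, we lose $(|N(x)\cap P|-1)_+$ edges. Between two parts joined by $m\ge1$ edges, we lose $m-1$. If these edges form a matching, the loss is $c(P,P')$. Otherwise some vertex of one part is complete to the other, so the $m$ edges form a connected graph $B$. Then
$$m-1\le 2m-|V(B)|=\sum_{x\in V(B)}(d_B(x)-1),$$
and the right side consists of terms of (5) for $P$ and $P'$.

No term of (5) is used twice. So at most $2p_2+2p_3+\sum c(P,P')$ parallel edges are lost, and the lemma follows. ∎

**Lemma 11.** *Every induced subgraph $J'$ of $J$ without isolated vertices contains a family of disjoint parts with gain at least $|V(J')|/2$.*

*Proof.* We use induction, the empty graph being trivial. The words thick and thin always refer to $J$.

*Case 1: $\delta(J')\le3$.* Let $u$ have minimum degree in $J'$, and put $Y=N_{J'}(u)$. Let $X$ be the set of vertices whose neighbourhood in $J'$ is exactly $Y$. The set $X$ is independent and has a common neighbour in $W$, so $|X|\le3$.

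By the choice of $u$, the graph $J'-(X\cup Y)$ has no isolated vertex. Take a family for it by induction. No vertex of $X$ has a neighbour in a part of this family.

If $|X|+|Y|\le4$, add one edge between $X$ and $Y$, which increases the gain by two. Otherwise $|X|,|Y|\ge2$ and $|X|+|Y|\le6$. Add two disjoint edges between $X$ and $Y$, which increases the gain by at least three. In both cases the increase is at least $(|X|+|Y|)/2$.

*Case 2: $\delta(J')\ge4$.* By (4), every vertex lies in a triangle of $J'$. Form $\mathcal P$ by taking a maximal family of disjoint triangles of $J'$, followed by a maximal matching of thick edges on the remaining vertices.

Let $Z$ be the set of uncovered vertices. Each $z\in Z$ lies in a triangle that meets a chosen triangle $P$, so $z$ is joined to $P$ by a thick edge. Assign $z$ to one such $P$. Let $z(P)$ be the number of vertices assigned to $P$, and put $c(P)=\sum_{P'\ne P}c(P,P')$.

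If $c(P,P')>0$, any two edges between $P$ and $P'$ lie in an induced 4-cycle whose other two edges are thick. By Lemma 9, at most one edge between $P$ and $P'$ is thick. Therefore
$$c(P)\le\text{the number of thin edges with an end in }P. \tag{6}$$

Let $P=\{u,v\}$ be a chosen edge. We claim that $c(P)\le2$. If each of $u,v$ meets at most one thin edge, this follows from (6). Otherwise, say $u$ meets two thin edges. By (4), $u$ has only two neighbours in $J$ outside $N[v]$. Every $P'$ with $c(P,P')=1$ contains one of them, which proves the claim.

Now let $P$ be a chosen triangle. By (4), at most seven maximal cliques of $J$ meet $P$. Each thin edge at $P$ is one of these cliques. Each vertex assigned to $P$ lies in one of them that has size at least three. Such a clique contains at most one vertex of $Z$, by maximality of the matching. Hence $c(P)+z(P)\le7$.

Summing over $\mathcal P$,
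$$2g(\mathcal P)=\sum_{|P|=2}(4-c(P))+\sum_{|P|=3}(10-c(P))\ge2p_2+3p_3+|Z|=|V(J')|. \qquad ∎$$

## 6. Proof of Theorem 1

Let $I$ be the set of isolated vertices of $J$. For $x\notin W$, put $k(x)=|N(x)\cap I|$. Since $I$ is independent, (1) gives
$$k(x)\le d(x)-6. \tag{7}$$

Choose edges $v_1a_1,\dots,v_ma_m$ greedily as follows. While some $v_i\in I$ is adjacent to none of $a_1,\dots,a_{i-1}$, use Lemma 6(i) to choose an edge $v_ia_i$ lying in at most two triangles. Then $a_i\notin W$, and the chosen edges are disjoint parts. When the process stops,
$$|I|\le\sum_{i=1}^m k(a_i)\le4m+\sum_{x\notin W}(k(x)-4)_+. \tag{8}$$

Take a family for $J-I$ from Lemma 11, and add these edges in order to obtain $\mathcal P$. The vertex $v_i$ has no neighbour in any earlier part, so each addition increases the gain by two. Hence $2g(\mathcal P)\ge|W|-|I|+4m$.

The graph $G/\mathcal P$ has at least ten vertices and no $K_7$ minor. By (A), Lemma 10 and (8),
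$$-30\ge2\Phi(G/\mathcal P)\ge\sum_{x\in V(G)}(d(x)-10)+|W|-|I|+4m\ge\sum_{x\notin W}\sigma(x), \tag{9}$$
where $\sigma(x)=d(x)-10-(k(x)-4)_+$. By (7), $\sigma(x)\ge0$ if $d(x)\ge10$, and $\sigma(x)=-1$ if $d(x)=9$.

It remains to account for the vertices in 5-cliques. Let $U$ be the union of all 5-cliques of $G$, and put $h=|U|$. The set $U$ is disjoint from $W$ and contains every vertex of degree nine outside $W$. So $\sigma\ge0$ outside $U\cup W$ and $\sigma+1\ge0$ on $U$. By (9),
$$\sum_{x\in U}(\sigma(x)+1)\le h-30,$$
and in particular $h\ge30$.

For $x\in U$, let $d_U(x)=|N(x)\cap U|$. Since $I\cap U=\emptyset$, we have $\sigma(x)+1\ge d(x)-k(x)-9\ge d_U(x)-9$. Consequently every $K\subseteq U$ satisfies
$$\sum_{x\in K}(d_U(x)-9)\le h-30. \tag{10}$$

Suppose every two 5-cliques share at least two vertices, and let $K$ be one of them. Every vertex of $U\setminus K$ has at least two neighbours in $K$. The left side of (10) is therefore at least $20+2(h-5)-45=2h-35$, which exceeds $h-30$.

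So there are two 5-cliques whose union $K$ has size $s\in\{9,10\}$. The set $K$ spans at least 20 edges. By (B), (C) and Lemma 7, every 5-clique has at most $11-s$ vertices outside $K$. Thus every vertex of $U\setminus K$ has at least $s-6$ neighbours in $K$. The left side of (10) is at least
$$40+(s-6)(h-s)-9s,$$
which equals $3h-68$ or $4h-90$. Both exceed $h-30$, since $h\ge30$. This contradiction proves Theorem 1. ∎

## 7. Proof of Theorem 2

For larger cliques, completing a single neighbourhood suffices.

**Proposition 12.** *Let $t\ge8$ and $q=2t-7$. If a $q$-minimal graph has a vertex $v$ of degree at most $q+2$, then it has a $K_t$ minor.*

*Proof.* Put $H=H_v$. By (1), $\alpha(H)\le3$. If $\alpha(H)=1$, then $N[v]$ is a clique of order at least $q+1\ge t$.

*Suppose $\alpha(H)=2$.* In a $q$-colouring of the graph with $v$ deleted, exactly $p=d(v)-q\le2$ colours occur twice on $N(v)$. The Kempe set $R$ has $q-p\ge t-1$ vertices.

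Consider the $p$ monochromatic pairs in turn. If the current pair has a common neighbour in $R$ that has not yet been used, contract the pair into it. That vertex becomes adjacent to all the rest of $R$.

If some pair has no unused common neighbour, then the unused vertices are covered by two cliques, namely the non-neighbours of the two members of the pair. Adding the used vertices to one of these cliques, Lemma 5(a) gives a clique minor of order $|R|+1\ge t$.

Otherwise the reduction has $p$ universal vertices, and $q-2p$ other vertices with no independent triple. If $q-2p\ge7$, the latter contain a triangle and a disjoint edge. Lemma 5(a), with $c=p+5$, gives a clique minor of order $1+(q+5)/2=t$. In the only remaining case, $t=8$ and $p=2$. The five other vertices then induce a rich graph, and Lemma 5(b) gives a $K_8$ minor.

*Suppose $\alpha(H)=3$.* Then $d(v)=q+2$. By (2), the complement in $N(v)$ of any independent triple is a Kempe set of size $q-1\ge8$. By Lemma 5(a), we need a reduction with two disjoint cliques of total size six. Any four vertices contain an edge, so either a $K_4$ or two disjoint triangles will do.

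Fix an independent triple and use the notation of Section 3, with $N_1$ largest. Then $|N_1|\ge3$, and we may assume $|P_1|\le3$. There is a three-element set $D$ containing an edge with $P_1\subseteq D\subseteq N_1$. This is clear if $|P_1|\ge2$. If $|P_1|\le1$, then $8\le|P_1|+|N_2|+|N_3|$ forces $|N_1|\ge4$. So $N_1$ contains an edge, which we extend to $D$.

At least five vertices lie in $R\setminus D\subseteq N_2\cup N_3$. By symmetry there is a three-element set $D'\subseteq N_2\setminus D$. If $D'$ contains an edge, use $s_1$ and $s_2$ to make $D$ and $D'$ triangles.

Otherwise take $D'$ as the independent triple instead, and contract all three of its vertices into $s_2$. Since $D'$ dominates $H$, the vertex $s_2$ becomes universal. Together with $s_1$ and an edge of $D$, it forms a $K_4$. ∎

For $t\in\{8,9\}$, a minor-minimal counterexample to Theorem 2 is $(2t-7)$-minimal. By (A), it has a vertex of degree at most $2t-5$. Proposition 12 gives a $K_t$ minor, a contradiction. This proves Theorem 2. ∎
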